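\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Trep}{\operatorname{Trep}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathbf T}
\newcommand{\PP}{\mathbf P}
\newcommand{\m}{\mathfrak m}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\oo}{\mathfrak o}
\newcommand{\q}{\mathfrak q}
\newcommand{\pp}{\mathfrak p}

\begin{document}

\title{Tensor categories of minimal superexponential growth}
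\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Deligne, a symmetric tensor category over $\mathbb C$ whose
tensor powers grow exponentially comes from a supergroup. The next possible
rate of growth is $\sqrt{n!}$. We prove that, at this rate, the invariant
tensors of an object with no subobjects of exponential growth are freely
generated by bilinear ones, with coefficients in the representations of a
supergroup. The same is true if the lengths of the tensor powers are bounded
by $(n!)^c$ for some $c<2/3$. When the coefficients are trivial, a simple
object of this growth is of one of four types, and its mixed tensor powers
form the diagram category associated with $\gl(\infty)$, $\oo(\infty)$,
$\q(\infty)$ or $\pp(\infty)$. In the semisimple case we obtain a
characterization of products of Deligne's categories $\Rep GL_t$ and
$\Rep O_t$ by their growth.

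\medskip
\noindent 2020 MSC: 18M05, 18M25, 17B10, 17B65.

\medskip
\noindent Keywords and phrases: symmetric tensor categories, Deligne
categories, queer and periplectic superalgebras, growth of tensor powers.
\end{abstract}

\maketitle

\section{Introduction}

Several symmetric monoidal categories arise from classical groups by letting
the rank go to infinity. The categories $\Trep\mathfrak g$ of tensor modules
over $\gl(\infty)$, $\oo(\infty)$ and $\mathfrak{sp}(\infty)$ were studied in
\cite{DPS} and \cite{SS1}. Up to parity, the orthogonal and symplectic cases
are the same, and the general linear and orthosymplectic superalgebras add
nothing to the list \cite{Se}. The two strange series do give new categories.
The periplectic case is treated in \cite{Se}, and the queer case by
Grantcharov and Serganova in \cite{GS}. Thus there are four families,
$$\gl,\qquad \oo,\qquad \q,\qquad \pp .$$
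In each of them the morphisms between tensor powers are given by Brauer-type
diagrams without cups. Allowing cups produces four rigid categories: the
oriented Brauer and Brauer categories \cite{D2}, the oriented Brauer--Clifford
category \cite{JK}, \cite{BCK}, and the periplectic Brauer category \cite{KT}.
See \cite{EHS}, \cite{Co} and \cite{ES} for abelian envelopes of the first,
second and fourth.

Each of the four rigid categories is universal for an object with some extra
structure. This does not explain why they should be singled out among all
tensor categories, or whether there is a fifth. For supergroups such an
explanation is provided by Deligne's theorem \cite{D1}: their representation
categories are exactly the tensor categories of \emph{moderate growth}, in
which the length of $X^{\otimes n}$ is at most exponential in $n$. If $X$ does
not have moderate growth, then $\dim\End(X^{\otimes n})\ge n!$. The four
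families attain this bound up to an exponential factor. The other familiar
examples, such as Deligne's $\Rep S_t$ and the oligomorphic categories of
\cite{HS}, grow faster.

The goal of this paper is to prove that the four families are characterized by
their growth. Let $X$ be an object of a symmetric tensor category over
$\mathbb C$, and set
$$\iota(X)=\limsup_{n\to\infty}\frac{\log\dim\Hom(\one,X^{\otimes n})}{\log n!},
\qquad
\gamma(X)=\limsup_{n\to\infty}\frac{\log\operatorname{length}(X^{\otimes n})}{\log n!}.$$
Suppose that $X$ has no nonzero subobject of moderate growth, and let $Z$ be
the largest subobject of $X\otimes X$ of moderate growth. By Deligne's theorem
$Z$ is a representation of a supergroup. Our main result
(Theorem~\ref{th:main} and Corollary~\ref{cor:fft}) says that if
$\iota(X)\le 1/2$, or if $\gamma(X)<2/3$, then
\begin{equation}\label{eq:fft}
\Hom(\one,X^{\otimes n})=\bigoplus_{\pi}\Hom(\one,Z^{\otimes\pi}),
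\end{equation}
where $\pi$ runs over the perfect matchings of $n$ points and
$Z^{\otimes\pi}$ has one factor $Z$ for each pair of $\pi$. In other words,
both fundamental theorems of classical invariant theory in the stable range
follow from a bound on growth.

We then apply \eqref{eq:fft} to $X\oplus X^*$, where $X$ is simple and not of
moderate growth. If the corresponding $Z$ is a supervector space, then
$\iota(X\oplus X^*)$ takes its least possible value $1/2$ if and only if the
mixed tensor powers of $X$ form one of the four diagram categories
(Theorem~\ref{th:four}). In particular the list is complete, and the queer and
periplectic categories belong to it on the same footing as the other two. For
semisimple categories we recover the whole category. A semisimple category
generated by such slowly growing objects, whose only objects of moderate
growth are supervector spaces, is a product of categories $\Rep GL_t$ and
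$\Rep O_t$ with $t\notin\mathbb Z$ (Corollary~\ref{cor:semisimple}).

The closest earlier recognition theorems that we know assume much more.
Kazhdan and Wenzl \cite{KW} start from the fusion rules. Larsen's alternative
\cite{Ka}, \cite{GT} starts from a reductive group and the exact values of
some low moments. Growth of tensor powers is studied in \cite{CEO}, mainly for
objects of moderate growth. We assume only an asymptotic upper bound, and our
categories need not be semisimple or come from groups.

The proof combines ideas from two subjects. Following Deligne's construction
of fiber functors, we extend scalars to a large simple algebra, over which
every object has enough vectors. The tensors over this algebra form a free
twisted commutative algebra. This is an instance of the theorem of Erman, Sam
and Snowden on big polynomial rings \cite{ESS}. An invariant tensor is
therefore a polynomial in indecomposable tensors, which need not be invariant.
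The main step is to show that the linear and bilinear tensors in its leading
term descend to subobjects of moderate growth. Here we use a form of the
universality of generic tensors, cf.\ \cite{KZ}, \cite{BDDE}, \cite{SS2}.
Indecomposable tensors of order three or more are then excluded by counting.

We point out two things that are not proven here. We do not know whether the
constant $2/3$ can be raised to $1$, the value of $\gamma$ for the generator
of $\Rep S_t$. Also, outside the semisimple case we determine the mixed tensor
powers of $X$, and this determines all their subquotients only under an
additional hypothesis (Remark~\ref{rem:envelope}).

The paper is organized as follows. Section 2 contains conventions and three
lemmas on free commutative algebras. In Section 3 we construct the extension
of scalars. In Section 4 we study the subobjects of moderate growth in
$X^{\otimes n}$ and prove the main theorem. Section 5 contains the
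classification.

\section{Preliminaries}

\subsection{Tensor categories}
Throughout, $\C$ is an essentially small $\mathbb C$-linear abelian rigid
symmetric monoidal category with $\End(\one)=\mathbb C$, in which every object
has finite length. We assume that $\C$ contains the category of
finite-dimensional supervector spaces. This can always be arranged by taking
the Deligne product with that category. The parity change is denoted by $\Pi$,
and $\Hom$ denotes the supervector space of even and odd morphisms. Dimension
means total dimension. The sign rule is in force, and we write $\pm$ for signs
that play no role.

We call an object \emph{moderate} if it is annihilated by some Schur functor.
By \cite{D1} this is equivalent to an exponential bound on the lengths of its
tensor powers, and moderate objects are closed under direct sums, tensor
products, duals and subquotients. Hence every object $Y$ has a largest
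moderate subobject $Y_{\md}$.

Clearly $\iota(Y)\le\gamma(Y)$. If $X$ is not moderate, then $\mathbb C[S_k]$
embeds in $\End(X^{\otimes k})$ for all $k$, and therefore
\begin{equation}\label{eq:lower}
\tfrac12\le\iota(X\oplus X^*)\le\gamma(X\oplus X^*).
\end{equation}

\subsection{Twisted commutative algebras}
Let $\Omega$ be a field of characteristic zero. A \emph{twisted commutative
algebra} $A$ assigns to each finite set $I$ a supervector space $A_I$ over
$\Omega$, functorially in bijections, and has a unital, associative and
commutative product $A_I\otimes A_J\to A_{I\sqcup J}$. Modules are defined in
the same way. We call the elements of $I$ \emph{slots}, and write $A_n$ for
$A_{[n]}$, where $[n]=\{1,\dots,n\}$. For a finite-dimensional supervector
space $U$ we have the supercommutative algebra
$A(U)=\bigoplus_nA_n\otimes_{S_n}U^{\otimes n}$.

Let $P=(P_I)$ be such a collection of spaces with $P_\emptyset=0$. The free
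algebra on $P$ is given by
$$\Sym(P)_I=\bigoplus_{\pi}\ \bigotimes_{B\in\pi}P_B,$$
where $\pi$ runs over the set partitions of $I$. A \emph{monomial} is a
product of elements of the spaces $P_B$, $B\in\pi$. We call the sets $B$ its
\emph{blocks} and the factors its \emph{labels}. The \emph{support} of
$f\in\Sym(P)_I$ is the set of $\pi$ for which the component $f_\pi$ is
nonzero. A \emph{point} of $\Sym(P)(U)$ is an even linear functional $\eta$ on
$P(U)$. The corresponding maximal ideal is denoted by $\m_\eta$.

\begin{lemma}\label{lem:count}
Suppose that the support of $f\in\Sym(P)_n$ contains a partition with $r$
blocks. Then the $S_{nk}$-translates of $f^k\in\Sym(P)_{nk}$ span a space of
dimension at least
$$\frac{(nk)!}{(rk)!\,c^k},$$
where $c$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $\pi$ be the given partition and $p$ the number of partitions of $[n]$.
The support of $f^k$ has at most $p^k$ elements, and contains the disjoint
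union of $k$ copies of $\pi$. There are at least $(nk)!/((rk)!\,(n!)^k)$
partitions of $[nk]$ with the same block sizes as this union. Each of them
lies in the support of some translate, hence in the support of a member of any
basis consisting of translates. So we can take $c=p\cdot n!$.
\end{proof}

The next lemma and its proof are taken from \cite{ESS}. We include the
argument because we need it for superalgebras.

\begin{lemma}\label{lem:ess}
Let $R=\bigoplus_{d\ge0}R_d$ be a graded supercommutative algebra with
$R_0=\Omega$. Suppose that for each nonzero homogeneous $a$ of positive degree
there is an even or odd derivation $\partial$ of degree $-1$ with
$\partial a\ne0$. Then any homogeneous lift of a basis of $R_+/R_+^2$
generates $R$ freely.
\end{lemma}

\begin{proof}
The lift generates $R$. Suppose that there is a relation. Let $d$ be minimal
such that the generators of degree at most $d$ satisfy a relation, and choose
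one involving as few generators of degree $d$ as possible. Let $x$ be one of
these. Let $R'$ be the subalgebra generated by the others together with all
generators of smaller degree. Then $x\notin R'$, and we have a homogeneous
relation
$$a_kx^k+a_{k-1}x^{k-1}+\dots+a_0=0,\qquad a_i\in R',\quad a_k\ne0,\quad k\ge1,$$
with $k=1$ if $x$ is odd. Choose it with $k$ minimal, and then with
$\deg a_k$ minimal. Every derivation of degree $-1$ maps $R'$ and $x$ into
$R'$.

If $\deg a_k>0$, applying a derivation with $\partial a_k\neq0$ contradicts
minimality. So we may take $a_k=1$. Since $x\notin R'$, we have $k\ge2$ and
$kx+a_{k-1}\ne0$. A derivation with $\partial(kx+a_{k-1})\ne0$ now gives a
relation of degree $k-1$ in $x$, again a contradiction.
\end{proof}

Our third lemma passes from one special point to the generic point. It is
closely related to the injectivity of free modules proven in \cite{SS2}.

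\begin{lemma}\label{lem:generic}
Let $A=\Sym(P)$, where $\bigoplus_nP_n$ is finite-dimensional. Let $M$ be a
finitely generated $A$-module and $x\in M_\emptyset$ a homogeneous element. If
$x\in\m_\eta M(U)$ for some point $\eta$ of $A(U)$, then $hx=0$ for some
finite set $I$ and some nonzero $h\in A_I$.
\end{lemma}

\begin{proof}
The part of $P(U\oplus U')$ that is linear in $U'$ has the form $D\otimes U'$,
where $D$ depends only on $U$. Take $U'=D^*$ and $W=U\oplus U'$. Let $\zeta$
be the point of $A(W)$ which equals $\eta$ on $P(U)$, is the evaluation
pairing on $D\otimes U'$, and vanishes in higher degrees in $U'$.

Consider the map $\Hom(U,W)\to P(U)^*$, $\phi\mapsto\phi^*\zeta$. It sends the
inclusion to $\eta$. The restriction of its differential at the inclusion to
$\Hom(U,U')$ is the transpose of the polarization map $P(U)\to D\otimes U$.
The latter is injective, because $P_\emptyset=0$ and the characteristic is
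zero. Hence the differential is surjective.

Let $S=A(W)/\m_\zeta^k$, and let $\zeta_S$ be the tautological $S$-valued
point of $A(W)$. By Hensel's lemma the inclusion lifts to an even $S$-linear
map $\phi:S\otimes U\to S\otimes W$ with $\phi^*\zeta_S=\eta$. The induced map
$M(U)\to S\otimes_{A(W)}M(W)$ kills $\m_\eta M(U)$ and sends $x$ to $x$. Thus
$x\in\m_\zeta^kM(W)$ for all $k$.

The algebra $A(W)$ is noetherian and finite over its even part, and $M(W)$ is
finitely generated. By Krull's intersection theorem, $x$ is killed by an
element outside $\m_\zeta$. Therefore the kernel of the morphism $A\to M$,
$a\mapsto ax$, is nonzero.
\end{proof}

\section{The functor $\omega$}

\subsection{Extension of scalars}
For a commutative algebra $\K$ in $\operatorname{Ind}\C$ set
$$\omega(Y)=\Hom(\one,\K\otimes Y),\qquad Y\in\C.$$
We call the elements of $\omega(Y)$ the \emph{vectors} of $Y$. There are
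natural products $\omega(Y)\otimes\omega(Y')\to\omega(Y\otimes Y')$ and
pairings $\omega(Y)\otimes\omega(Y^*)\to\omega(\one)$. Thus an element of
$\omega(Y_1\otimes\dots\otimes Y_n)$ can be evaluated on vectors of
$Y_1^*,\dots,Y_n^*$.

We say that $\K$ is \emph{simple} if it has exactly two ideals. In this case
every nonzero homogeneous element of $\omega(\one)$ is invertible. Since odd
elements have square zero, $\Omega=\omega(\one)$ is a field.

The following construction is modelled on \cite[\S2]{D1}. The non-nilpotence
statement in its proof is a variant of the main theorem of \cite{Sn}.

\begin{proposition}\label{prop:K}
There is a simple commutative algebra $\K$ with the following property.
\begin{enumerate}
\item[(P)] Every nonzero $\varphi\in\omega(Y_1\otimes\dots\otimes Y_n)$ takes
a nonzero value on some homogeneous vectors $y_i\in\omega(Y_i^*)$.
\end{enumerate}
\end{proposition}

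\begin{proof}
Let $\K$ be any simple algebra, and let $\varphi\ne0$ be homogeneous. We first
embed $\K$ in a simple algebra over which $\varphi$ takes a nonzero value. The
$\K$-linear map $\K\otimes Y_1^*\otimes\dots\otimes Y_n^*\to\K$ defined by
$\varphi$ is surjective, and so are its tensor powers over $\K$. Hence
$\varphi^k\in\omega(Y_1^{\otimes k}\otimes\dots\otimes Y_n^{\otimes k})$ is
nonzero for all $k$.

If $k\ge l^2$, every Young diagram of size $k$ has a row or a column of length
at least $l$. It follows that no nonzero vector of an $S_k$-module is killed
by all symmetrizers and antisymmetrizers of $l$-element subsets, since their
common kernel is a submodule. Fix $l$, take $k$ large, and apply this to the
$n$ commuting actions of $S_k$ one after another. We obtain subsets
$J_1\supset\dots\supset J_n$ of $[k]$, with $|J_n|=l$, such that $\varphi^k$
remains nonzero when, for all $i$, the copies of $Y_i$ indexed by $J_i$ are
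symmetrized or antisymmetrized. It then survives the same operations over
$J_n$, and consequently so does $\varphi^l$.

One choice of the $n$ signs works for infinitely many $l$. Put $Y_i'=Y_i$ or
$Y_i'=\Pi Y_i$ according to this choice. Then $\varphi$ defines a
non-nilpotent, hence even, element of the algebra
$\K\otimes\Sym(Y'_1\oplus\dots\oplus Y'_n)$. Invert this element and pass to
the quotient $\K'$ by a maximal ideal. The algebra $\K'$ is simple and
contains $\K$. The maps $Y_i'\to\K'$ are homogeneous vectors of $Y_i^*$ over
$\K'$, and the value of $\varphi$ on them is invertible.

A union of a chain of simple algebras is simple. Starting with $\K=\one$,
transfinite induction therefore gives a simple extension over which all forms
$\varphi$ defined over $\K$ take a nonzero value. Repeat this countably many
times and take the union. Every form over the union is defined at some stage,
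so (P) holds.
\end{proof}

From now on $\K$ is fixed. By (P), a $\K$-linear map
$\K\otimes Y_1\otimes\dots\otimes Y_n\to\K\otimes Y$ that vanishes on all
products of vectors is zero.

\begin{lemma}\label{lem:omega}
\begin{enumerate}
\item[(i)] The functor $\omega$ is exact and faithful, and the product
$\omega(Y)\otimes_\Omega\omega(Y')\to\omega(Y\otimes Y')$ is injective.
\item[(ii)] An object $Y$ is moderate if and only if $\dim\omega(Y)<\infty$.
In this case the product in {\rm(i)} is bijective for all $Y'$.
\item[(iii)] If the values of a morphism
$\phi:Y_1\otimes\dots\otimes Y_n\to Y$ on products of vectors span a
finite-dimensional space, then the image of $\phi$ is moderate.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Left exactness is clear. Let $Y\to Y'$ be an epimorphism with $Y'\ne0$,
and let $E\subset Y\otimes Y'^*$ be the preimage of
$\one\subset Y'\otimes Y'^*$. By (P), the epimorphism $E\to\one$ takes the
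value $1$ on an even vector of $E$. This vector is a $\K$-linear section of
$\K\otimes Y\to\K\otimes Y'$. Thus $\omega$ is exact. Applying (P) to the
identity of a nonzero object $Y$ shows that $\omega(Y)\ne0$.

By (P) again, any linearly independent homogeneous vectors
$x_1,\dots,x_r\in\omega(Y)$ admit dual vectors $x_i^*\in\omega(Y^*)$. This
gives the injectivity of the product.

(ii) and (iii). Suppose that the values of $\phi$ span a space with basis
$x_1,\dots,x_r$. The vectors $x_i$ and $x_i^*$ define a projection $p$ of
$\K\otimes Y$ onto the free module with basis $x_1,\dots,x_r$. By (P) we have
$p\phi=\phi$. Hence $\omega(\operatorname{Im}\phi)$ is spanned by the $x_i$.

Taking $\phi=\mathrm{id}$, we see that if $\omega(Y)$ is finite-dimensional,
then $\K\otimes Y$ is free of finite rank. In this case a Schur functor kills
$Y$, and the product is bijective. This also proves (iii). Conversely, for any
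Schur functor $\mathbb S$ the space $\mathbb S(\omega(Y))$ embeds in
$\omega(\mathbb S(Y))$ by (i), and no Schur functor kills an
infinite-dimensional supervector space.
\end{proof}

\subsection{The algebra of tensors}
Fix $X\in\C$. The spaces $\T_I=\omega(X^{\otimes I})$ form a twisted
commutative algebra over $\Omega$. An element of $\T_n$ is called
\emph{decomposable} if it is a sum of products of elements of positive degree.
For each $n>0$ choose an $S_n$-stable $\mathbb Z_2$-graded complement $\PP_n$
to the decomposable elements.

\begin{proposition}\label{prop:free}
The natural map $\Sym(\PP)\to\T$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $R=\T(\Omega^n)=\bigoplus_d\omega(\Sym^d(\mathbb C^n\otimes X))$. Then
$R_+/R_+^2=\PP(\Omega^n)$. Contraction with a homogeneous vector of
$(\mathbb C^n\otimes X)^*$ is a derivation of $R$ of degree $-1$. By (P), an
element of positive degree that is killed by all these derivations is zero.
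Lemma~\ref{lem:ess} shows that $R$ is freely generated by $\PP(\Omega^n)$. Now
take the components of weight $(1,\dots,1)$.
\end{proof}

\section{Moderate subobjects of tensor powers}

In this section we assume that $X_{\md}=0$, and set $Z=(X\otimes X)_{\md}$.

\subsection{Specializations}
Fix $e\ge1$ and $e$ distinguished slots $v_1,\dots,v_e$, which we identify
with $[e]$. The spaces $F_I=\T_{I\sqcup[e]}$ form a $\T$-module. By
Proposition~\ref{prop:free} it is free: $F=\T\otimes G$, where $G_J$ is spanned
by the monomials on $J\sqcup[e]$ all of whose blocks meet $[e]$. Note that
$G_\emptyset=\T_e$.

Let $\eta$ be a point of $\T(U)$ and let $w\in\T_n$. Identify $e$ of the slots
of $w$ with $v_1,\dots,v_e$, and put homogeneous elements $u$ of $U$ in the
remaining slots. We obtain an element of $F(U)$. Its image
$$w(u;v_1,\dots,v_e)_\eta\in F(U)/\m_\eta F(U)=G(U)$$
is called a \emph{specialization} of $w$. To compute it, expand $w$ in
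monomials and replace each label whose block contains no distinguished slot by
its value under $\eta$. The other labels are left as they are.

Let $Z'$ be either $0$ or $Z$. In the second case we assume that
$\omega(Z)\subset\PP_2$. We write $\equiv$ for congruence in $G(U)$ modulo the
monomials that have a factor $z(u,v_i)$ with $z\in\omega(Z')$ and $u\in U$.

\begin{proposition}\label{prop:descent}
Let $x\in\T_e$ be homogeneous. Suppose that $x$ is congruent to a linear
combination of specializations, at one point $\eta$, of vectors of moderate
subobjects of tensor powers of $X$. Then $x\in\omega((X^{\otimes e})_{\md})$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the finite set of moderate subobjects involved. By
Lemma~\ref{lem:omega}(ii) there is a finite-dimensional $P\subset\PP$, stable
under the symmetric groups, such that $A=\Sym(P)$ contains $x$, $\omega(Z')$
and $\omega(W)$ for all $W\in\mathcal W$.

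For finite sets $I\subset L$, let $N(I,L)\subset X^{\otimes(L\sqcup[e])}$ be
the sum of the following subobjects. In each of them, $X$ stands in all slots
not mentioned.
\begin{enumerate}
\item[(a)] An object $W\in\mathcal W$ placed, in any order, in slots
$J\sqcup[e]$ with $J\subset I$.
\item[(b)] The object $Z'$ placed in slots $\{i,v\}$ with $i\in I$ and
$v\in[e]$.
\end{enumerate}
By Lemma~\ref{lem:omega}, the space $\omega(N(I,L))$ is spanned by the
corresponding products $wa$ and $za$, where $w\in\omega(W)$,
$z\in\omega(Z')$ and $a\in\T$.

Let $\mathcal N_I$ be the span of those products for which $L=I$ and $a\in A$.
The spaces $M_I=A_{I\sqcup[e]}/\mathcal N_I$ form a finitely generated
$A$-module, and the hypothesis says that the image of $x$ lies in
$\m_\eta M(U)$. By Lemma~\ref{lem:generic}, there is a nonzero homogeneous
$h\in A_I$, for some $I$, such that $hx\in\mathcal N_I$.

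Let $L=I_0\sqcup\dots\sqcup I_e$ be the disjoint union of $e+1$ copies of $I$,
and put
$$K=\bigcap_{t=0}^eN(I_t,L).$$
Then $\omega(K)$ contains $h^{e+1}x$, with one factor $h$ on each $I_t$. We
claim that
\begin{equation}\label{eq:pure}
\omega(K)\subset\T_L\cdot A_e .
\end{equation}

Choose a basis of each $\PP_B$ containing a basis of $P_B$. This gives a basis
of $\T_{L\sqcup[e]}$ consisting of monomials. A basis monomial that occurs in
an element of $\omega(N(I_t,L))$ satisfies at least one of the following
conditions.
\begin{enumerate}
\item[$(a_t)$] Every block meeting $[e]$ lies in $I_t\sqcup[e]$ and has its
label in $P$.
\item[$(b_t)$] Some block has the form $\{i,v\}$ with $i\in I_t$ and
$v\in[e]$.
\end{enumerate}
Consider a monomial that occurs in an element of $\omega(K)$. Condition
$(b_t)$ can hold for at most $e$ values of $t$, so $(a_t)$ holds for some $t$.
For $s\ne t$ this excludes $(b_s)$, so $(a_s)$ holds too. Hence every block
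meeting $[e]$ lies in $[e]$ and has its label in $P$. This proves
\eqref{eq:pure}.

Now consider the contraction $K\otimes(X^*)^{\otimes L}\to X^{\otimes e}$,
which is a morphism in $\C$. By \eqref{eq:pure}, its values on products of
vectors lie in the finite-dimensional space $A_e$. By
Lemma~\ref{lem:omega}(iii) its image is moderate. Finally, $h^{e+1}\ne0$, so by
(P) one of these values is a nonzero multiple of $x$.
\end{proof}

\begin{corollary}\label{cor:indec}
The space $\omega(Z)$ contains no nonzero decomposable element.
\end{corollary}

\begin{proof}
Suppose that $z\in\omega(Z)$ is a nonzero homogeneous element of
$\PP_1\otimes\PP_1$. For a suitable one-dimensional $U$ and a suitable $\eta$,
the specialization $z(u;v_1)_\eta$ is a nonzero element of $\T_1$.
Proposition~\ref{prop:descent} with $Z'=0$ shows that it lies in
$\omega(X_{\md})=0$, a contradiction.
\end{proof}

\subsection{Leading terms}
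By Corollary~\ref{cor:indec} we may choose the generators so that
$\PP_2=\omega(Z)\oplus\PP_2'$, with $\PP_2'$ stable under $S_2$. From now on we
take $Z'=Z$, and we only consider monomials in which the label of each
two-element block lies in $\omega(Z)$ or in $\PP_2'$. A block with label in
$\omega(Z)$ is called an \emph{edge}. All other blocks are called
\emph{ordinary}.

The \emph{type} of a monomial is the pair $(j,b)$, where $j$ is the number of
edges and $b$ is the number of ordinary blocks. We order the types
lexicographically. The \emph{leading term} of a nonzero $f\in\T_n$ is its
nonzero component of smallest type.

\begin{proposition}\label{prop:leading}
Let $W\subset X^{\otimes n}$ be moderate and let $f\in\omega(W)$ be nonzero
and homogeneous. Then every ordinary block in the leading term of $f$ has at
least three elements.
\end{proposition}

\begin{proof}
Let $f_0$ be the leading term and $(j,b)$ its type. Consider a nonzero
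component of $f_0$ given by a partition $\{B_0,B_1,\dots,B_r\}$ together with
a choice of the blocks that are edges, and assume that $B_0$ is ordinary. For
$1\le i\le r$ choose a homogeneous linear functional $\xi_i$ on the space of
labels of $B_i$, which is $\omega(Z)$, $\PP_2'$ or $\PP_{B_i}$. Contracting
the component with $\xi_1,\dots,\xi_r$ gives a label $g$ of $B_0$. We call $g$
a \emph{coefficient} of $f_0$.

To these data we attach a \emph{model} $(U,\eta)$. The space $U$ has a basis
$u_s$, $s\in[n]\setminus B_0$. The functional $\eta$ is given by $\xi_i$ on the
labels of $B_i$ evaluated at $(u_s)_{s\in B_i}$. It vanishes on all other
weight spaces of $\PP(U)$ and, when $|B_i|=2$, on the other summand of
$\PP_2$. The parities of the $u_s$ are chosen so that $\eta$ is even. In a
direct sum of models, $\eta$ is defined to be zero on the weight spaces that
involve more than one summand.

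Put $u_s$ in the slot $s$ of $f$ for all $s\notin B_0$, and specialize. A
monomial of $f$ can contribute only if each of its blocks disjoint from $B_0$
is one of the $B_i$, and is an edge exactly when $B_i$ is. We call the
remaining $B_i$, $i\ge1$, \emph{absorbed}. They are covered by the blocks that
meet $B_0$. We will repeatedly use the following observation.
\begin{enumerate}
\item[$(*)$] If exactly one block meets $B_0$, this block is ordinary, and
some $B_i$ is absorbed, then the type of the monomial is smaller than $(j,b)$.
Hence the monomial does not occur in $f$.
\end{enumerate}

\smallskip
\emph{Step 1: $f_0$ has no one-element blocks.} Otherwise there is a
coefficient $g\ne0$ with $B_0=\{v\}$. In $f(u;v)_\eta$, the monomials with no
absorbed blocks contribute $\pm g$. In any other contributing monomial the
block of $v$ is an edge, by $(*)$. Hence $f(u;v)_\eta\equiv\pm g$.
Proposition~\ref{prop:descent} gives $g\in\omega(X_{\md})=0$, a contradiction.

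\smallskip
\emph{Step 2.} Let $g$ be a coefficient with $B_0=J\sqcup\{v\}$ and model
$(U,\eta)$. Let $(U',\eta')$ be another model, and let $u'_J$ be a family of
distinct basis vectors of $U'$, indexed by $J$, that form a proper subset of
one of its blocks. We claim that
\begin{equation}\label{eq:linear}
f(u,u'_J;v)_{\eta\oplus\eta'}\equiv\pm g(u'_J,v).
\end{equation}
Indeed, a block that meets $J$ and does not contain $v$ has value zero. So in
a contributing monomial the block of $v$ contains $B_0$. If this block is an
edge, the contribution is congruent to zero. If it is ordinary, then it equals
$B_0$ by $(*)$, and these monomials contribute $\pm g(u'_J,v)$.

\smallskip
\emph{Step 3: $f_0$ has no ordinary two-element blocks.} Otherwise there is a
nonzero coefficient $g\in\PP_2'$ with $B_0=\{v_1,v_2\}$. Let $(U,\eta)$ be its
model, and consider $f(u;v_1,v_2)_\eta$. The monomials with no absorbed blocks
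contribute an element $x\in\T_2$ such that
\begin{equation}\label{eq:x}
x\in\pm g+\omega(Z)+\PP_1\otimes\PP_1 .
\end{equation}

Now take a contributing monomial with an absorbed block. If $v_1$ and $v_2$
were in the same block, this block would have at least three elements, which
is impossible by $(*)$. So they lie in different blocks. If one of these is an
edge, the contribution is congruent to zero. Suppose that both are ordinary.
If $j'$ edges and $b'$ ordinary blocks are absorbed, the monomial has type
$(j-j',\,b+1-b')$. This is at least $(j,b)$, so $j'=0$ and $b'=1$. Thus the
monomial belongs to $f_0$, and exactly one block $B_i$ is absorbed. By Step 1,
the blocks of $v_1$ and $v_2$ are $J_1\sqcup\{v_1\}$ and $J_2\sqcup\{v_2\}$,
where $B_i=J_1\sqcup J_2$ and both $J_1$ and $J_2$ are nonempty.

For fixed $i$ and $J_1$, the sum of these contributions is obtained by
contracting a component of $f_0$ with the functionals $\xi_k$, $k\ne i$. A
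tensor in two factors lies in the tensor product of the spans of its
contractions. Therefore this sum is a linear combination of products
$$g_1(u_{J_1},v_1)\,g_2(u_{J_2},v_2),$$
where $g_1$ and $g_2$ are coefficients of $f_0$. Add to $(U,\eta)$, as direct
summands, models for all the coefficients $g_1,g_2$ that occur. This does not
change $f(u;v_1,v_2)_\eta$. By \eqref{eq:linear}, each of the above products
is now congruent, up to sign, to a specialization of
$f\otimes f\in\omega(W\otimes W)$.

We conclude that $x$ is congruent to a linear combination of specializations
of $f$ and $f\otimes f$. By Proposition~\ref{prop:descent}, $x\in\omega(Z)$.
This contradicts \eqref{eq:x}, because
$\T_2=\omega(Z)\oplus\PP_2'\oplus(\PP_1\otimes\PP_1)$ and $g\neq0$.
\end{proof}

\subsection{The main theorem}
For a perfect matching $\pi$ of $[n]$, let
$Z^{\otimes\pi}\subset X^{\otimes n}$ be the subobject obtained by placing $Z$
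on each pair of $\pi$. Set $Z_n=\sum_\pi Z^{\otimes\pi}$. In particular,
$Z_n=0$ if $n$ is odd.

\begin{theorem}\label{th:main}
Let $X$ be an object of $\C$ with no nonzero moderate subobjects.
\begin{enumerate}
\item[(i)] The sum $Z_n=\sum_\pi Z^{\otimes\pi}$ is direct.
\item[(ii)] If $\iota(X)\le1/2$, then every morphism $\one\to X^{\otimes n}$
factors through $Z_n$.
\item[(iii)] If $\gamma(X)<2/3$, then $(X^{\otimes n})_{\md}=Z_n$ for all $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Lemma~\ref{lem:omega}(ii), the space $\omega(Z^{\otimes\pi})$ is
spanned by the monomials whose blocks are the pairs of $\pi$ and are all
edges. These spaces are linearly independent by Proposition~\ref{prop:free},
and $\omega$ is exact and faithful.

For (ii) and (iii), suppose that a moderate subobject
$W\subset X^{\otimes n}$ is not contained in $Z_n$. Choose a homogeneous
$f\in\omega(W)$ outside $\omega(Z_n)$, and let $(j,b)$ be the type of its
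leading term. If $b=0$, then $j=n/2$ and every monomial of $f$ consists of
edges, contrary to the choice of $f$. Hence $b\ge1$. Put $m=n-2j$. By
Proposition~\ref{prop:leading},
\begin{equation}\label{eq:three}
m\ge3b .
\end{equation}

(ii) Let $W$ be the image of a homogeneous morphism $\one\to X^{\otimes n}$,
and let $f$ be this morphism. All translates of $f^k$ belong to
$\Hom(\one,X^{\otimes nk})$. The support of $f$ contains a partition with
$j+b$ blocks, and $j+b<n/2$ by \eqref{eq:three}. Lemma~\ref{lem:count} and
Stirling's formula give
$$\iota(X)\ge1-\frac{j+b}{n}>\frac12 .$$

(iii) We first remove the edges from $f$. Let $H_n^i\subset X^{\otimes n}$ be
the sum of the $S_n$-translates of $Z^{\otimes i}\otimes X^{\otimes(n-2i)}$,
and set $X^{[n]}=X^{\otimes n}/H_n^1$. By Lemma~\ref{lem:omega}, the space
$\omega(H_n^i)$ is spanned by the monomials with at least $i$ edges. Thus the
spaces $\omega(X^{[n]})$ form the free twisted commutative algebra on the
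ordinary labels. Moreover, the natural morphism
$$\bigoplus_\sigma Z^{\otimes\sigma}\otimes X^{[m]}\longrightarrow
H_n^j/H_n^{j+1},$$
where $\sigma$ runs over the sets of $j$ disjoint pairs in $[n]$, becomes an
isomorphism after applying $\omega$. Hence it is an isomorphism.

We have $f\in\omega(W\cap H_n^j)$. Choose $\sigma$ to be the set of edges of a
monomial in the leading term of $f$. Project $W\cap H_n^j$ to the summand
indexed by $\sigma$, and let $W'$ be the image of the resulting morphism
$$(W\cap H_n^j)\otimes(Z^*)^{\otimes j}\longrightarrow X^{[m]}.$$
Then $W'$ is moderate. Contracting $f$ with suitable vectors of $Z^*$, we
obtain $f'\in\omega(W')$ whose support contains a partition with $b$ blocks.

Let $M_k\subset X^{[mk]}$ be the sum of the $S_{mk}$-translates of the image
of $W'^{\otimes k}$. By Lemma~\ref{lem:count},
$$\dim\omega(M_k)\ge\frac{(mk)!}{(bk)!\,c^k}.$$
Each composition factor of $M_k$ is a subquotient of $W'^{\otimes k}$, so its
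image under $\omega$ has dimension at most $d^k$, where $d=\dim\omega(W')$.
Since $M_k$ is a subquotient of $X^{\otimes mk}$, we get
$$\operatorname{length}(X^{\otimes mk})\ge\frac{(mk)!}{(bk)!\,(cd)^k}.$$
By \eqref{eq:three} this gives $\gamma(X)\ge1-b/m\ge2/3$, a contradiction.
Hence $(X^{\otimes n})_{\md}\subset Z_n$, and the opposite inclusion is clear.
\end{proof}

\begin{corollary}\label{cor:fft}
Suppose that $X_{\md}=0$, and that $\iota(X)\le1/2$ or $\gamma(X)<2/3$. Then
\eqref{eq:fft} holds for all $n$. In particular, there is a constant $C$ such
that $\dim\Hom(\one,X^{\otimes n})\le C^n\sqrt{n!}$ for all $n$.
\end{corollary}

\begin{proof}
The first statement is immediate from Theorem~\ref{th:main}. For the second,
there are $(n-1)!!\le\sqrt{n!}$ matchings when $n$ is even, and the length of
$Z^{\otimes n/2}$ is at most exponential in $n$.
\end{proof}

\section{Classification}

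\subsection{The four diagram categories}
We recall four rigid symmetric monoidal supercategories. Each is generated by
one object, and is universal for the structure indicated.
\begin{enumerate}
\item[$(\gl)$] The oriented Brauer category with parameter $t$: an object of
categorical dimension $t$ \cite{D2}.
\item[$(\oo)$] The Brauer category with parameter $t$: an object of
categorical dimension $t$ with an even nondegenerate symmetric form \cite{D2}.
\item[$(\q)$] The oriented Brauer--Clifford category: an object with an odd
endomorphism of square $1$ and trace $0$ \cite{BCK}.
\item[$(\pp)$] The periplectic Brauer category: an object with an odd
nondegenerate symmetric form \cite{KT}.
\end{enumerate}
In each case the morphism spaces are spanned by diagrams, that is, by perfect
matchings of the tensor factors. In cases $(\gl)$ and $(\q)$ the matchings
respect the orientation. In case $(\q)$ each strand may carry one mark,
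standing for the odd endomorphism. The marked diagrams without cups are the
ones which describe the morphisms between tensor powers in $\Trep\q(\infty)$,
see \cite[\S5.1]{GS}.

For $X\in\C$ put $\widehat X=X\oplus X^*$. Let $\mathcal T(X)$ be the full
subcategory of $\C$ whose objects are the tensor products of copies of $X$ and
$X^*$, with both even and odd morphisms.

\begin{theorem}\label{th:four}
Let $X$ be a simple object of $\C$ which is not moderate. Assume that
$(\widehat X\otimes\widehat X)_{\md}$ is a supervector space. Then the
following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\iota(\widehat X)=1/2$.
\item[(ii)] Possibly after replacing $X$ by $\Pi X$, the category
$\mathcal T(X)$ is equivalent to one of the categories $(\gl)$, $(\oo)$,
$(\q)$, $(\pp)$, by a symmetric monoidal equivalence that sends $X$ to the
generating object.
\end{enumerate}
Both conditions hold if $\gamma(\widehat X)<2/3$.
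\end{theorem}

\begin{proof}
Condition (ii) implies (i) by counting diagrams and using \eqref{eq:lower}.
Assume now that $\iota(\widehat X)=1/2$ or $\gamma(\widehat X)<2/3$.

By Schur's lemma, either $\End(X)=\mathbb C$, or $\End(X)$ is spanned by $1$
and an odd element $\xi$ with $\xi^2=1$. The trace of $\xi$ is an odd
endomorphism of $\one$, so it is zero. We call $X$ self-dual if there is an
even or odd isomorphism $X\simeq X^*$.

We claim that $X$ cannot be self-dual if $\xi$ exists. Otherwise $X$ has an
even nondegenerate bilinear form. It is unique up to a scalar, hence symmetric
or skew-symmetric. Taking adjoints then defines an involution
$a\mapsto a^\dagger$ of $\End(X)$ with
$(aa')^\dagger=(-1)^{p(a)p(a')}a'^\dagger a^\dagger$, where $p$ denotes
parity. Write $\xi^\dagger=c\,\xi$. Then $c^2=1$, because $\dagger$ is an
involution. But $1=(\xi^2)^\dagger=-c^2$, a contradiction.

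If $X$ is not self-dual, we therefore have a functor to $\mathcal T(X)$ from
$(\gl)$ or from $(\q)$, according to whether $\End(X)$ has dimension one or
two. If $X$ is self-dual, it has a nondegenerate form that is unique up to a
scalar. The form is even or odd, and it is symmetric after replacing $X$ by
$\Pi X$ if necessary. This gives a functor from $(\oo)$ or from $(\pp)$.

It remains to show that the functor is fully faithful. Let $Y=X$ in the
self-dual case and $Y=\widehat X$ otherwise. Then $Y_{\md}=0$, and $Y$
satisfies the growth hypothesis of Corollary~\ref{cor:fft}. By assumption
$Z=(Y\otimes Y)_{\md}$ is a supervector space, namely $\Hom(\one,Y\otimes Y)$.
In each of the four cases, the diagrams consisting of one strand give a basis
of this space. By \eqref{eq:fft}, the diagrams on $n$ points give a basis of
$\Hom(\one,Y^{\otimes n})$. By rigidity, the diagrams give a basis of every
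morphism space of $\mathcal T(X)$. Since they span the morphism spaces of the
diagram category, the functor is fully faithful.
\end{proof}

\begin{remark}
All four cases occur. The categories $\Rep GL_t$ and $\Rep O_t$ with
$t\notin\mathbb Z$ give the first two. For the other two, take an ultraproduct
of the categories of finite-dimensional $\q(n)$-modules or $\pp(n)$-modules,
identify its ground field with $\mathbb C$, and consider the tensor
subcategory generated by the natural module $X$. Restriction to $\gl(n)$ shows
that $\widehat X^{\otimes m}$ has length at most $C^m\sqrt{m!}$. It also shows
that a moderate subobject of $\widehat X\otimes\widehat X$ consists of
$\gl(n)$-invariants, and a direct check shows that such a submodule is
trivial.
\end{remark}

\begin{remark}
The assumption on $(\widehat X\otimes\widehat X)_{\md}$ excludes, for example,
the external tensor product of the generator of $\Rep GL_t$ with an
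irreducible representation of dimension at least two of a supergroup. Such
objects are covered by Theorem~\ref{th:main}. Indeed, let $X$ be self-dual with
$X_{\md}=0$ and $\gamma(X)<2/3$. Then for all moderate $W$ and $W'$ we have
$$\Hom(W\otimes X^{\otimes n},W'\otimes X^{\otimes m})
=\bigoplus_\pi\Hom(W\otimes W'^*,Z^{\otimes\pi}),$$
where $\pi$ runs over the perfect matchings of $n+m$ points. These objects
thus form a Brauer category with coefficients in the representations of a
supergroup.
\end{remark}

\subsection{Semisimple categories}
Recall that $\Rep GL_t$ and $\Rep O_t$ are the Karoubi envelopes of the
additive envelopes of $(\gl)$ and $(\oo)$. They are semisimple if and only if
$t\notin\mathbb Z$, see \cite{D2}.

\begin{corollary}\label{cor:semisimple}
Let $\C$ be semisimple and generated by $X$ together with the supervector
spaces. Assume that every moderate object of $\C$ is a supervector space. If
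$\iota(\widehat X)\le1/2$ or $\gamma(\widehat X)<2/3$, then
$$\C\simeq\mathrm{sVec}\boxtimes\Rep GL_{t_1}\boxtimes\dots\boxtimes
\Rep GL_{t_k}\boxtimes\Rep O_{s_1}\boxtimes\dots\boxtimes\Rep O_{s_l}$$
for some $k,l\ge0$ and some $t_i,s_j\in\mathbb C\setminus\mathbb Z$.
\end{corollary}

\begin{proof}
Let $X_1,\dots,X_r$ represent, up to parity change and duality, the simple
summands of $X$ other than $\one$ and $\Pi\one$. None of them is moderate, and
Theorem~\ref{th:four} applies to each. A simple object of a semisimple tensor
category has nonzero categorical dimension. In case $(\q)$ we have
$X_i\simeq\Pi X_i$, and in case $(\pp)$ we have $X_i^*\simeq\Pi X_i$, so the
dimension would be zero. Hence, after changing parities, each $X_i$ is of type
$(\gl)$ or $(\oo)$.

Let $Y$ be the direct sum of the objects $X_i$ of type $(\oo)$ and the objects
$\widehat X_i$ for $X_i$ of type $(\gl)$. Up to the parities of its summands,
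$Y$ is a summand of $\widehat X$, so Corollary~\ref{cor:fft} applies to it. No
invariant of $Y\otimes Y$ involves two different indices $i$. By
\eqref{eq:fft}, the functor from the product of the $r$ diagram categories to
$\C$ is fully faithful. Every object of $\C$ is a summand of a direct sum of
tensor powers of $Y$ and their parity shifts, which gives the equivalence.
Each factor is semisimple, so its parameter is not an integer.
\end{proof}

\begin{remark}\label{rem:envelope}
In the situation of Theorem~\ref{th:four}, suppose in addition that every
object of $\C$ is a quotient of a direct sum of objects of $\mathcal T(X)$ and
their parity shifts. A fully faithful embedding with this quotient property is
an abelian envelope, see \cite{CEOP}. Thus $\C$ is the abelian envelope of the
diagram category, with parity shifts adjoined, and is determined by the type
of $X$ and its dimension. We do not know whether the quotient property is
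automatic when $X$ generates $\C$ and $\gamma(\widehat X)<2/3$.
\end{remark}

\begin{thebibliography}{CEOP}

\bibitem[BDDE]{BDDE} A. Bik, A. Danelon, J. Draisma, R. Eggermont,
\emph{Universality of high-strength tensors}, Vietnam J. Math. 50 (2022).

\bibitem[BCK]{BCK} J. Brundan, J. Comes, J. Kujawa, \emph{A basis theorem for
the degenerate affine oriented Brauer--Clifford supercategory}, Canad. J.
Math. 71 (2019).

\bibitem[Co]{Co} K. Coulembier, \emph{Monoidal abelian envelopes}, Compos.
Math. 157 (2021).

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof, V. Ostrik, \emph{Asymptotic
properties of tensor powers in symmetric tensor categories}, Pure Appl. Math.
Q. 20 (2024).

\bibitem[CEOP]{CEOP} K. Coulembier, P. Etingof, V. Ostrik, B. Pauwels,
\emph{Monoidal abelian envelopes with a quotient property}, J. Reine Angew.
Math. 794 (2023).

\bibitem[DPS]{DPS} E. Dan-Cohen, I. Penkov, V. Serganova, \emph{A Koszul
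category of representations of finitary Lie algebras}, Adv. Math. 289 (2016).

\bibitem[D1]{D1} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J.
2 (2002).

\bibitem[D2]{D2} P. Deligne, \emph{La cat\'egorie des repr\'esentations du
groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in:
Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.

\bibitem[EHS]{EHS} I. Entova-Aizenbud, V. Hinich, V. Serganova, \emph{Deligne
categories and the limit of categories $\Rep(GL(m|n))$}, Int. Math. Res. Not.
(2020).

\bibitem[ES]{ES} I. Entova-Aizenbud, V. Serganova, \emph{Deligne categories
and the periplectic Lie superalgebra}, Mosc. Math. J. 21 (2021).

\bibitem[ESS]{ESS} D. Erman, S. Sam, A. Snowden, \emph{Big polynomial rings
and Stillman's conjecture}, Invent. Math. 218 (2019).

\bibitem[GS]{GS} D. Grantcharov, V. Serganova, \emph{Tensor representations of
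$\q(\infty)$}, arXiv preprint, 2016.

\bibitem[GT]{GT} R. Guralnick, P. H. Tiep, \emph{Decompositions of small
tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).

\bibitem[HS]{HS} N. Harman, A. Snowden, \emph{Oligomorphic groups and tensor
categories}, arXiv preprint, 2022.

\bibitem[JK]{JK} J. H. Jung, S.-J. Kang, \emph{Mixed Schur--Weyl--Sergeev
duality for queer Lie superalgebras}, J. Algebra 399 (2014).

\bibitem[Ka]{Ka} N. Katz, \emph{Larsen's alternative, moments, and the
monodromy of Lefschetz pencils}, in: Contributions to automorphic forms,
geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[KW]{KW} D. Kazhdan, H. Wenzl, \emph{Reconstructing monoidal
categories}, Adv. Soviet Math. 16, Part 2 (1993).

\bibitem[KZ]{KZ} D. Kazhdan, T. Ziegler, \emph{Properties of high rank
subvarieties of affine spaces}, Geom. Funct. Anal. 30 (2020).

\bibitem[KT]{KT} J. Kujawa, B. Tharp, \emph{The marked Brauer category}, J.
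Lond. Math. Soc. 95 (2017).

\bibitem[SS1]{SS1} S. Sam, A. Snowden, \emph{Stability patterns in
representation theory}, Forum Math. Sigma 3 (2015).

\bibitem[SS2]{SS2} S. Sam, A. Snowden, \emph{Stable representation theory:
beyond the classical groups}, arXiv preprint, 2021.

\bibitem[Se]{Se} V. Serganova, \emph{Classical Lie superalgebras at infinity},
in: Advances in Lie superalgebras, Springer INdAM Ser. 7, 2014.

\bibitem[Sn]{Sn} A. Snowden, \emph{The spectrum of a twisted commutative
algebra}, arXiv:2002.01152.

\end{thebibliography}

\end{document}
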